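\documentclass[preprint,12pt]{elsarticle}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}
\newtheorem{conjecture}{Conjecture}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\AG}{\mathrm{AG}}
\newcommand{\PG}{\mathrm{PG}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}

\begin{document}

\begin{frontmatter}
\title{On the nonexistence of full-rank tilings of $\Z_p^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1970, R\'edei conjectured that if $\Z_p^3$, with $p$ prime, is the direct sum of two subsets containing $0$, then one of them lies in a proper subgroup. This conjecture is closely related to the direction problem in finite geometry and to the strong cylinder conjecture of Ball. The latter asserts that a set of $p^2$ points of $\AG(3,p)$ meeting every plane in a multiple of $p$ points is a union of $p$ parallel lines. The two conjectures have been verified for $p\le 13$ and $p\le 7$, respectively. In this paper, we prove both of them for all primes. We project the set onto the quotient groups of order $p$, derive a vanishing power sum modulo $p$, and study it by means of plane curves. As consequences, we obtain the weak cylinder conjecture and show that every tiling of $\Z^3$ by a generating tile of prime size is a lattice tiling.
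\end{abstract}

\begin{keyword}
Full-rank tiling \sep R\'edei's conjecture \sep Cylinder conjecture \sep Direction problem

\MSC[2020] 05B45 \sep 20K01 \sep 51E20 \sep 52C22
\end{keyword}
\end{frontmatter}

\section{Introduction}
More than half a century ago, R\'edei \cite{R70} posed a conjecture on the ways in which an elementary abelian group of order $p^3$ can be factored into two subsets. It belongs to the theory of factorizations of abelian groups, but it can also be read as a statement on tilings of $\Z^3$ by a tile of prime size. Moreover, it leads to a basic question in finite geometry, namely which sets of $p^2$ points in a three-dimensional affine space leave many directions undetermined.

We begin with the terminology. Throughout, $p$ is a prime, and we identify $\Z_p^n$ with $\F_p^n$ and with the affine space $\AG(n,p)$. A pair $(A,B)$ of subsets of an abelian group $G$ is a \emph{tiling} of $G$ if each element of $G$ is uniquely of the form $a+b$ with $a\in A$ and $b\in B$. The tiling is \emph{normalized} if $0\in A\cap B$, which can always be achieved by translating $A$ and $B$. A normalized tiling has \emph{full rank} if each of $A$ and $B$ generates $G$.

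\begin{conjecture}[R\'edei's conjecture]\label{conj:redei}
For every prime $p$, the group $\Z_p^3$ has no full-rank tiling.
\end{conjecture}

Szab\'o and Ward \cite{SW98} verified Conjecture \ref{conj:redei} for $p\le 11$, and Szab\'o \cite{S11} added the case $p=13$. For full-rank tilings of elementary abelian groups of other ranks, we refer to \cite{OS07}.

\begin{example}
The set $A=\{0,e_1,e_2,e_3,e_1+e_3\}$ generates $\Z_5^3$, and the linear form $x_1+2x_2+3x_3$ takes the values $0,1,2,3,4$ on it. Hence $A$ and the kernel of this form give a tiling. On the other hand, the subgroup $\langle e_3\rangle$ of $\Z_p^3$ forms a tiling with the graph of an arbitrary function $\Z_p^2\to\Z_p$. Thus either factor of a tiling may generate the group, and the question is whether both can.
\end{example}

A subset $X$ of $\AG(n,p)$ \emph{determines} the direction $\langle d\rangle$, where $d\ne 0$, if two distinct points of $X$ differ by a multiple of $d$. The two-dimensional analogue of Conjecture \ref{conj:redei} follows from a theorem of R\'edei and Megyesi.

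\begin{theorem}[{\cite{R70}, see also \cite{LS81}}]\label{th:RM}
A set of $p$ points of $\AG(2,p)$ which is not a line determines at least $(p+3)/2$ directions.
\end{theorem}

In dimension three, a union of $p$ parallel lines is called a \emph{cylinder}. A subset of $\AG(3,p)$ is \emph{$p$-divisible} if it meets every plane in a multiple of $p$ points. Cylinders are $p$-divisible. By a result of Ball and Lavrauw \cite{BL06}, so is every set of $p^2$ points with at least $p$ undetermined directions. The following two conjectures go back to Ball \cite{B08}, and the first implies the second.

\begin{conjecture}[Strong cylinder conjecture]\label{conj:strong}
Every $p$-divisible set of $p^2$ points of $\AG(3,p)$ is a cylinder.
\end{conjecture}

\begin{conjecture}[Weak cylinder conjecture]\label{conj:weak}
Every set of $p^2$ points of $\AG(3,p)$ with at least $p$ undetermined directions is a cylinder.
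\end{conjecture}

Blokhuis, Marino and Mazzocca \cite{BMM14} classified the generalized hyperfocused arcs of $\PG(2,p)$, which arise from a special configuration in Conjecture \ref{conj:strong}. De Beule, Demeyer, Mattheus and Sziklai \cite{DDMS19} studied the weight function obtained by projecting the set onto a plane, and treated a form of the weak conjecture for $p\le 13$ by computer. Kurz and Mattheus \cite{KM22} placed the problem in the theory of divisible codes and established the strong conjecture for $p\le 7$. More recently, Kiss, Mark\'o, Nagy and Somlai \cite{KMNS} described $p$-divisible multisets as linear combinations of cylinders. As far as we know, none of the three conjectures was previously known for infinitely many primes.

Our strategy has features in common with the work of Zhang and Zhou \cite{ZZ19} on lattice tilings by Lee spheres. They write a tiling as a group ring equation, project it onto a quotient group of prime order and reduce it modulo a prime. Contradictions then come either from power sums, as in the work of Kim \cite{K17}, or from the inversion formula and the fact that the coefficients count elements of a set. In \cite{ZZ19}, one quotient is used at a time. The group $\Z_p^3$ has $p^2+p+1$ quotients of order $p$, and we use all of them together, so that the power sums become polynomials in several variables.

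In this paper, we prove Conjectures \ref{conj:redei}, \ref{conj:strong} and \ref{conj:weak} for all primes $p$. Section \ref{sec:pre} links tilings to divisible sets and prepares a bound for point sets in $\PG(2,p)$. In Section \ref{sec:p2}, we consider sets of size $p^2$ and prove the two cylinder conjectures; see Theorem \ref{th:cylinder} and Corollary \ref{coro:weak}. In Section \ref{sec:p}, we turn to sets of size $p$ and deduce R\'edei's conjecture; see Theorem \ref{th:redei}. There we also show that tilings of $\Z^3$ by a generating tile of prime size are lattice tilings, as conjectured for all dimensions by Horak and Kim \cite{HK18}. Some remaining questions are mentioned in Section \ref{sec:conclusion}.

\section{Preliminaries}\label{sec:pre}
\subsection{Tilings and the direction problem}
Let $G$ be a finite abelian group with character group $\widehat G$. We regard a subset of $G$ as the sum of its elements in the group ring $\Z[G]$, so that $(A,B)$ is a tiling exactly when $AB=G$. The coefficients of $X=\sum_g x_g g\in\Z[G]$ are recovered from its character values by the \emph{inversion formula}
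\begin{equation}\label{eq:inversion}
x_g=\frac1{|G|}\sum_{\chi\in\widehat G}\chi(X)\overline{\chi(g)}.
\end{equation}
The characters of $\Z_p^3$ are the maps $\chi_\xi(x)=\zeta^{\xi\cdot x}$, where $\xi\in\F_p^3$ and $\zeta$ is a primitive $p$-th root of unity.

We write $\K$ for the algebraic closure of $\F_p$. Since $\sum_{t\in\F_p}t^j=0$ for $0\le j\le p-2$, every polynomial $f\in\K[x_1,\dots,x_n]$ satisfies
\begin{equation}\label{eq:sum}
\sum_{x\in\F_p^n}f(x)=0\qquad\text{if }\deg f<n(p-1).
\end{equation}
The next two lemmas are known, and we include their short proofs.

\begin{lemma}\label{lm:disjoint}
Let $(A,B)$ be a tiling of $G=\Z_p^3$ with $|A|=p$. Then no direction is determined by both $A$ and $B$.
\end{lemma}
\begin{proof}
Suppose that $A$ determines $\langle d\rangle$, and let $\xi\neq 0$ satisfy $\xi\cdot d=0$. A sum of $p$ powers of $\zeta$ vanishes only if they are all distinct. Hence $\chi_\xi(A)\ne0$, and $AB=G$ gives $\chi_\xi(B)=0$. Thus every nontrivial character of $G/\langle d\rangle$ vanishes on the image of $B$ in $\Z[G/\langle d\rangle]$. As $|B|=p^2$, all coefficients of this image equal $1$ by \eqref{eq:inversion}. So $B$ does not determine $\langle d\rangle$.
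\end{proof}

\begin{lemma}[\cite{BL06}]\label{lm:divisible}
A set $B$ of $p^2$ points of $\AG(3,p)$ with at least $p$ undetermined directions is $p$-divisible.
\end{lemma}
\begin{proof}
Consider the form $\Phi(\xi_0,\xi)=\sum_{b\in B}(\xi_0+\xi\cdot b)^{p-1}$ of degree $p-1$. If $\langle d\rangle$ is undetermined, then $B$ maps bijectively onto $\F_p^3/\langle d\rangle$. By \eqref{eq:sum}, $\Phi$ vanishes at all $(\xi_0,\xi)\in\K^4$ with $\xi\cdot d=0$. Therefore $\Phi$ has $p$ pairwise non-proportional linear factors, and so $\Phi=0$. If $H$ is the plane $\xi_0+\xi\cdot x=0$ of $\AG(3,p)$, then $\Phi(\xi_0,\xi)$ equals $p^2-|B\cap H|$ modulo $p$.
\end{proof}

\subsection{Divisible sets and their projections}
Let $B$ be a $p$-divisible set of size $p^2$. The coefficients of its images in the quotient groups of order $p$ are the numbers $|B\cap H|$, where $H$ runs through the affine planes. We embed $\AG(3,p)$ in $\PG(3,p)$ by $x\mapsto(1,x)$ and define
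\[
\mu(H)=\frac{|B\cap H|}{p}-1
\]
for every plane $H$ of $\PG(3,p)$, including the plane at infinity. Thus $\mu(H)$ is an integer and $\mu(H)\ge-1$. We call $H$ \emph{empty} if $\mu(H)=-1$ and \emph{heavy} if $\mu(H)\ge1$. The set of empty planes is denoted by $\cE$.

Part (b) of the following standard count is the inversion formula for $B$, written in terms of these projections.

\begin{lemma}\label{lm:count}
For every line $L$ and every point $x$ of $\PG(3,p)$, the following hold.
\begin{enumerate}[label=(\alph*)]
\item $\sum_{H\supset L}\mu(H)=|B\cap L|-1$.
\item $\sum_{H\ni x}\mu(H)$ equals $p-1$ if $x\in B$, and $-1$ if $x\notin B$.
\item $\sum_H\mu(H)=-1$ and $\sum_H\mu(H)(\mu(H)+1)=p(p-1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The sum of $|B\cap H|$ over the $p+1$ planes through $L$ is $p^2+p|B\cap L|$. Over the $p^2+p+1$ planes through $x$, it is $p^3+2p^2$ if $x\in B$ and $p^3+p^2$ otherwise. Over all $p^3+p^2+p+1$ planes, it is $p^2(p^2+p+1)$. This proves (a), (b) and the first part of (c). Finally, by (b),
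\[
\sum_H\mu(H)(\mu(H)+1)=\frac1p\sum_{x\in B}\sum_{H\ni x}\mu(H)=p(p-1).\qedhere
\]
\end{proof}

For a line $L$ disjoint from $B$, let $j(L)$ be the number of empty planes through $L$. By Lemma \ref{lm:count},
\begin{equation}\label{eq:j}
j(L)=1+\sum_{\substack{H\supset L\\ H\text{ heavy}}}\mu(H),
\qquad
|\cE|=1+\sum_{H\text{ heavy}}\mu(H).
\end{equation}

\subsection{Point sets and plane curves}
Let $S$ be a nonempty finite set of points in a projective space over $\K$, each given by a fixed coordinate vector. We say that $S$ \emph{carries a relation of degree $i$} if there are nonzero $c_P\in\K$ such that
\[
\sum_{P\in S}c_Pf(P)=0\qquad\text{for all forms $f$ of degree $i$.}
\]
In this case no form of degree $i$ vanishes at all points of $S$ but one. Taking products of linear forms, we see that $|S|\ge i+2$. Moreover, if a form $g$ of degree $\delta\le i$ does not vanish on all of $S$, then $\{P\in S:g(P)\ne0\}$ carries a relation of degree $i-\delta$.

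For $S$ in a projective plane, let $e(S)$ be the least degree of a nonzero form vanishing on $S$. We need the following classical fact; see \cite{EGH96}. If two ternary forms of degrees $a,b\ge 1$ are coprime and $k\ge a+b-2$, then for each of their common zeros there is a form of degree $k$ which vanishes at all the other common zeros but not at this one. This holds in every characteristic, because the Hilbert function of the complete intersection equals its length $ab$ in these degrees.

The next bound is of a well-known type; compare \cite{EP90,EGH96}.

\begin{lemma}\label{lm:CB}
Suppose that $S\subset\PG(2,\K)$ carries a relation of degree $i\ge1$, and let $e=e(S)$. Then
\[
|S|\ge
\begin{cases}
e(i+3-e),& 2e\le i+3,\\
\lfloor (i+3)^2/4\rfloor,& 2e>i+3.
\end{cases}
\]
In particular, if $|S|<3i$, then $e\le2$.
\end{lemma}
\begin{proof}
Let $U_k\subseteq\K^S$ be the space of evaluations of the forms of degree $k$. For $0\le k\le i$, the spaces $U_k$ and $U_{i-k}$ are orthogonal with respect to the nondegenerate bilinear form $\sum_Pc_Pu_Pv_P$. Hence
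\begin{equation}\label{eq:orth}
|S|\ge\dim U_k+\dim U_{i-k}.
\end{equation}
For $k<e$ we have $\dim U_k=\binom{k+2}{2}$. If $2e>i+3$, then \eqref{eq:orth} with $k=\lfloor i/2\rfloor$ gives the stated bound.

Now let $2e\le i+3$, and let $F$ be a nonzero form of degree $e$ vanishing on $S$. We claim that $F$ divides every form $g$ of degree $k\le i+2-e$ which vanishes on $S$. Otherwise $k\ge e$, and $D=\gcd(F,g)$ has degree $\delta<e$. The set $S'=\{P\in S:D(P)\ne0\}$ is then nonempty and carries a relation of degree $i-\delta$. However, $S'$ consists of common zeros of the coprime forms $F/D$ and $g/D$, and
\[
i-\delta\ge(e-\delta)+(k-\delta)-2.
\]
So some form of degree $i-\delta$ vanishes at all points of $S'$ but one. This contradiction proves the claim.

By the claim and \eqref{eq:orth} with $k=e-1$,
\[
|S|\ge\binom{e+1}{2}+\binom{i+3-e}{2}-\binom{i+3-2e}{2}=e(i+3-e).
\]
For $e\ge3$, the bound is at least $3i$ in both cases.
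\end{proof}

In the other direction, we have the bound of St\"ohr and Voloch. We recall its proof, since we need to count singular points too.

\begin{lemma}[\cite{SV86}]\label{lm:SV}
An irreducible plane curve over $\K$ of degree $\delta$, where $2\le\delta<p$, contains at most $\delta(\delta+p-1)/2$ points of $\PG(2,p)$.
\end{lemma}
\begin{proof}
Let $f=0$ be the curve and put $g=\sum_kx_k^p\,\partial f/\partial x_k$, a form of degree $\delta+p-1$. In each standard affine chart, Euler's identity gives
\[
g=\delta f+(x^p-x)f_x+(y^p-y)f_y.
\]
Hence $g-(\delta-1)f$ vanishes to order at least $2$ at every $\F_p$-rational point of the curve in that chart. The bound follows from B\'ezout's theorem unless $f$ divides $g$.

Suppose that $f$ divides $g$. We may assume that $x$ is a separating variable on the curve. Then $y^p-y=(x^p-x)y'$, where $y'=dy/dx$, and differentiating gives $y''=0$. Thus the expansion of $y$ in powers of $x-x(P)$ at a general point $P$ has no terms of degrees $2,\dots,p-1$. The tangent at $P$ then meets the curve with multiplicity at least $p>\delta$, which is impossible.
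\end{proof}

\begin{proposition}\label{prop:plane}
Let $p\ge5$ and $1\le i\le p-1$. Suppose that $S\subseteq\PG(2,p)$ carries a relation of degree $i$, and that no line contains more than $(p-1)/2$ points of $S$. Then
\[
e(S)\ge\frac{2i+7-p}{3}.
\]
If moreover $i\le p-3$, then
\[
|S|\ge\frac{(2i+7-p)(i+p+2)}{9}.
\]
\end{proposition}
\begin{proof}
Put $e=e(S)$ and $e_0=(2i+7-p)/3$. The second assertion says that $|S|\ge e_0(i+3-e_0)$.

Assume first that $2e\le i+3$, so that $e<p$. Take a curve of degree $e$ through $S$. Each of its irreducible components, say of degree $\delta$, contains at most $\delta(\delta+p-1)/2$ points of $S$. This holds by hypothesis for $\delta=1$ and by Lemma \ref{lm:SV} for $\delta\ge2$. Together with Lemma \ref{lm:CB}, we get
\[
e(i+3-e)\le|S|\le\frac{e(e+p-1)}2.
\]
Hence $e\ge e_0$. As $t(i+3-t)$ increases for $t\le(i+3)/2$, both assertions follow.

Assume now that $2e>i+3$. The number $u=i+3-2e_0=(2p-5-i)/3$ is positive, so $e>e_0$. If $i\le p-3$, then $u\ge1$, and Lemma \ref{lm:CB} gives
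\[
|S|\ge\frac{(i+3)^2-1}{4}\ge\frac{(i+3)^2-u^2}{4}=e_0(i+3-e_0).\qedhere
\]
\end{proof}

\section{Size equals $p^2$}\label{sec:p2}
In this section, $B$ is a $p$-divisible set of $p^2$ points of $\AG(3,p)$, and our aim is to show that it is a cylinder.

The argument runs as follows. In Section \ref{sub:empty}, we show that the empty planes $E$ have equations $\ell_E=0$ for which $\sum 1/\ell_E$ splits completely into linear factors and the power sum $\sum\ell_E^{p-2}$ vanishes. In Section \ref{sub:heavy}, we restrict these identities to a heavy plane $H$ and obtain a relation of high degree on the lines of $H$ which miss $B$. If $B$ is not a cylinder, Proposition \ref{prop:plane} shows that there are many such lines. This is possible only if each heavy plane has exactly $2p$ points of $B$ and most pairs of empty planes meet in a line lying on no third one. For such a pair $E,E'$, the equation $\ell_E=-\ell_{E'}$ has twice as many solutions in $B$ as $\ell_E=\ell_{E'}$. In Section \ref{sub:final}, we see that this would make a sum of squares negative.

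\subsection{The empty planes}\label{sub:empty}
For each plane $H$ of $\PG(3,p)$, let $\ell_H$ be a linear form over $\F_p$ defining $H$. The first lemma is the only step at which cylinders are excluded. Its proof views the projection of $B$ from a point as a polynomial, in the spirit of the weight function of \cite{DDMS19}.

\begin{lemma}\label{lm:point}
If $B$ is not a cylinder, then every point of $\PG(3,p)$ lies on at most $p-1$ empty planes.
\end{lemma}
\begin{proof}
Suppose that $x$ lies on at least $p$ empty planes. Then $x\notin B$. We regard
\[
\Psi=\sum_{H\ni x}\mu(H)\,\ell_H^{\,p-1}
\]
as a ternary form on the quotient plane at $x$, whose points are the lines $L$ through $x$. By Lemma \ref{lm:count},
\[
\Psi(L)=\sum_{H\ni x}\mu(H)-\sum_{H\supset L}\mu(H)=-|B\cap L|\quad\text{in }\F_p.
\]
An empty plane $E$ through $x$ is a line of the quotient plane, and $\Psi$ vanishes at its $p+1$ points. As $\Psi$ has degree $p-1$, it is divisible by $\ell_E$. There are at least $p$ such planes, so $\Psi=0$.

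It follows that every line through $x$ contains $0$ or $p$ points of $B$. On a line with $p$ points of $B$, the only remaining point is $x$, so $x$ lies at infinity. Hence $B$ is a cylinder.
\end{proof}

Part (c) of the next lemma extends a normalization which was found for generalized hyperfocused arcs in \cite{BMM14}.

\begin{lemma}\label{lm:identity}
The forms $\ell_E$, $E\in\cE$, can be scaled by elements of $\F_p^*$ so that the following hold.
\begin{enumerate}[label=(\alph*)]
\item For some $\gamma\in\F_p^*$, we have the identity of rational functions
\begin{equation}\label{eq:main}
\sum_{E\in\cE}\frac1{\ell_E}=\gamma\prod_H\ell_H^{\,\mu(H)}.
\end{equation}
\item We have the polynomial identity
\begin{equation}\label{eq:power}
\sum_{E\in\cE}\ell_E^{\,p-2}=0.
\end{equation}
\item If $p$ is odd and a line lies on exactly two empty planes $E$ and $E'$, then the plane $\ell_E+\ell_{E'}=0$ contains $2p$ points of $B$, and the plane $\ell_E-\ell_{E'}=0$ contains $p$ points of $B$.
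\end{enumerate}
\end{lemma}
\begin{proof}
(a) Put
\[
P=\prod_{H\text{ heavy}}\ell_H^{\,\mu(H)},\qquad Q=\prod_{E\in\cE}\ell_E.
\]
By \eqref{eq:j}, $\deg P=\deg Q-1$. Fix $E\in\cE$. The restrictions of $P$ and $Q/\ell_E$ to $E$ are nonzero products of linear forms. Again by \eqref{eq:j}, each line $L$ of $E$ occurs in both with multiplicity $j(L)-1$. Hence $P\equiv a_EQ/\ell_E\pmod{\ell_E}$ for some $a_E\in\F_p^*$. The form
\[
P-\sum_{E\in\cE}a_E\,Q/\ell_E
\]
is therefore divisible by every $\ell_E$, and so by $Q$. Its degree is less than $\deg Q$, so it is zero. Dividing by $Q$ and replacing $\ell_E$ by $\ell_E/a_E$, we obtain \eqref{eq:main}.

(b) Let $z\in\F_p^4$ represent a point of $B$. We evaluate \eqref{eq:main} at $z+\tau y$, where $y$ is a vector of indeterminates, and expand in powers of $\tau$. By Lemma \ref{lm:count}(b), the right-hand side is divisible by $\tau^{p-1}$. As $\ell_E(z)\in\F_p^*$, the coefficient of $(-\tau)^{p-2}$ on the left-hand side is
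\[
\sum_{E\in\cE}\frac{\ell_E(y)^{p-2}}{\ell_E(z)^{p-1}}=\sum_{E\in\cE}\ell_E(y)^{p-2}.
\]
This proves \eqref{eq:power}.

(c) Let $L=E\cap E'$. By \eqref{eq:j}, exactly one plane $H$ through $L$ is heavy, and $\mu(H)=1$. The right-hand side of \eqref{eq:main} restricts to zero on $H$. On $H$ we have $\ell_{E'}=\kappa\ell_E$ for some $\kappa\in\F_p^*$, and only the terms of $E$ and $E'$ on the left-hand side have a pole along $L$. Hence $\kappa=-1$, that is, $H$ is the plane $\ell_E+\ell_{E'}=0$. The plane $\ell_E-\ell_{E'}=0$ contains $L$ and differs from $E$, $E'$ and $H$. So it is neither empty nor heavy.
\end{proof}

From now on, the forms $\ell_E$ are scaled as in Lemma \ref{lm:identity}.

\subsection{Nonexistence of large plane sections}\label{sub:heavy}
For a heavy plane $H$, let $\cL_H$ be the set of lines of $H$ which are disjoint from $B$. Each empty plane meets $H$ in exactly one of them, so
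\begin{equation}\label{eq:fibres}
\sum_{L\in\cL_H}j(L)=|\cE|.
\end{equation}
In particular, $\cL_H$ is nonempty.

\begin{proposition}\label{prop:lines}
Assume that $B$ is not a cylinder. Let $H$ be a plane with $|B\cap H|=mp$, where $m\ge2$. Then $m\le(p-1)/2$ and
\[
|\cL_H|\ge\frac{(p+5-2m)(2p+1-m)}{9}.
\]
\end{proposition}
\begin{proof}
By \eqref{eq:j}, $j(L)\ge m$ for every $L\in\cL_H$. No empty plane contains two lines of $H$. Thus Lemma \ref{lm:point} shows that
\begin{equation}\label{eq:pencil}
\text{each point of $H$ lies on at most $(p-1)/m$ lines of $\cL_H$.}
\end{equation}
In particular, $m\le p-1$.

Choose coordinates $(t,y_1,y_2,y_3)$ over $\F_p$ with $\ell_H=t$. For $L\in\cL_H$, let $\lambda_L(y)$ be a linear form over $\F_p$ defining $L$ in $H$. If $E\in\cE$ meets $H$ in $L$, then
\[
\ell_E=\alpha_Et+\kappa_E\lambda_L,\qquad \alpha_E\in\F_p,\ \kappa_E\in\F_p^*.
\]
Define
\[
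c_L=\sum_{E\in\cE,\ E\supset L}\alpha_E^{\,m-1}\kappa_E^{-m}.
\]
We expand \eqref{eq:main} in powers of $t$ over $\F_p(y)$. The right-hand side has order exactly $\mu(H)=m-1$. The coefficient of $(-t)^{m-1}$ on the left-hand side is $\sum_Lc_L\lambda_L^{-m}$. Hence the set
\[
S=\{L\in\cL_H:c_L\ne0\}
\]
is nonempty.

Next we take the coefficient of $t^{m-1}$ in \eqref{eq:power}. Since $\binom{p-2}{m-1}\ne0$ in $\F_p$ and $\kappa_E^{p-1-m}=\kappa_E^{-m}$, we obtain
\begin{equation}\label{eq:relation}
\sum_{L\in S}c_L\lambda_L^{\,i}=0,\qquad\text{where } i=p-1-m.
\end{equation}
Thus $S$ contains at least two lines. They meet in a point, so \eqref{eq:pencil} gives $m\le(p-1)/2$. In particular, $p\ge5$ and $2\le i\le p-3$.

Finally, we view $S$ as a point set in the dual plane of $H$, the coordinates of $L$ being the coefficients of $\lambda_L$. As $i<p$, the multinomial coefficients of degree $i$ are nonzero in $\F_p$. Comparing coefficients in \eqref{eq:relation} therefore shows that $S$ carries a relation of degree $i$. By \eqref{eq:pencil}, no line of the dual plane contains more than $(p-1)/2$ points of $S$. Proposition \ref{prop:plane} now gives the required bound for $|S|$, and hence for $|\cL_H|$.
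\end{proof}

\begin{corollary}\label{coro:2p}
Assume that $B$ is not a cylinder, and put $N=p(p-1)/2$. Then $p\ge5$ and every heavy plane contains exactly $2p$ points of $B$. Moreover, there are exactly $N$ heavy planes and $N+1$ empty planes.
\end{corollary}
\begin{proof}
A heavy plane exists by Lemma \ref{lm:count}(c), so $p\ge5$ by Proposition \ref{prop:lines}. By Lemma \ref{lm:count}(c) and \eqref{eq:j},
\begin{equation}\label{eq:sizeE}
|\cE|=N+1-\sum_{H\text{ heavy}}\binom{\mu(H)}{2}.
\end{equation}
Suppose that some plane $H$ contains $mp$ points of $B$ with $m\ge3$. Then $3\le m\le(p-1)/2$, so that $p\ge 7$, and $|\cE|\le N$ by \eqref{eq:sizeE}. Since $j(L)\ge m$ for $L\in\cL_H$, equation \eqref{eq:fibres} and Proposition \ref{prop:lines} yield
\[
g(m):=m(p+5-2m)(2p+1-m)\le9N.
\]
On the interval $[3,(p-1)/2]$, the function $g$ is a product of positive linear functions. So $\log g$ is concave there, and $g$ attains its minimum at an endpoint. But
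\[
g(3)=6(p-1)^2>9N\qquad\text{and}\qquad g\Big(\frac{p-1}{2}\Big)=\frac{9(p^2-1)}2>9N,
\]
a contradiction. Hence $\mu(H)=1$ for every heavy plane, and the last assertion follows from \eqref{eq:sizeE} and \eqref{eq:j}.
\end{proof}

\subsection{The cylinder conjectures}\label{sub:final}
\begin{theorem}\label{th:cylinder}
For every prime $p$, a $p$-divisible set of $p^2$ points of $\AG(3,p)$ is a cylinder.
\end{theorem}
\begin{proof}
Suppose that $B$ is such a set and is not a cylinder. Then Corollary \ref{coro:2p} applies. Let $M$ be the number of ordered pairs $(E,E')$ of distinct empty planes with $j(E\cap E')\ge3$. We bound $M$ in two ways.

\medskip
\textbf{Claim 1:} $3M\le N(p-2)(p-11)/2$.

For each heavy plane $H$, equation \eqref{eq:fibres} and Proposition \ref{prop:lines} with $m=2$ give
\begin{align*}
\sum_{L\in\cL_H}(j(L)-2)&=N+1-2|\cL_H|\\
&\le\frac{p^2-p+2}{2}-\frac{2(p+1)(2p-1)}9=\frac{(p-2)(p-11)}{18}.
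\end{align*}
By \eqref{eq:j}, a line $L$ disjoint from $B$ lies on exactly $j(L)-1$ heavy planes. Summing over the $N$ heavy planes, we get
\[
\sum_{L\cap B=\emptyset}(j(L)-1)(j(L)-2)\le\frac{N(p-2)(p-11)}{18}.
\]
Now $M$ is the sum of $j(L)(j(L)-1)$ over the lines with $j(L)\ge3$. For these lines $j(L)\le3(j(L)-2)$, and the claim follows.

\medskip
\textbf{Claim 2:} $3M\ge(N+1)\,p(p-3)/2$.

We represent each point $b\in B$ by a fixed vector of $\F_p^4$. For $E,E'\in\cE$, put
\[
\nu(E,E')=|\{b\in B:\ell_E(b)=\ell_{E'}(b)\}|-|\{b\in B:\ell_E(b)=-\ell_{E'}(b)\}|.
\]
If $n_t(b)$ denotes the number of $E\in\cE$ with $\ell_E(b)=t$, then
\begin{equation}\label{eq:squares}
\sum_{E,E'\in\cE}\nu(E,E')=\frac12\sum_{b\in B}\sum_{t\in\F_p}\big(n_t(b)-n_{-t}(b)\big)^2\ge0.
\end{equation}
We have $\nu(E,E)=p^2$, because $p$ is odd and $E$ is empty. If $E\ne E'$ and $j(E\cap E')=2$, then $\nu(E,E')=-p$ by Lemma \ref{lm:identity}(c). For the remaining $M$ pairs, $\nu(E,E')\le2p$, since no plane contains more than $2p$ points of $B$. Dividing \eqref{eq:squares} by $p$, we find
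\[
p(N+1)-\big(N(N+1)-M\big)+2M\ge0.
\]
As $N-p=p(p-3)/2$, this is Claim 2.

\medskip
For $p\ge5$, both $p(p-3)$ and $p(p-3)-(p-2)(p-11)=10p-22$ are positive. So the two claims contradict each other.
\end{proof}

Combining Theorem \ref{th:cylinder} with Lemma \ref{lm:divisible}, we obtain Conjecture \ref{conj:weak}.

\begin{corollary}\label{coro:weak}
For every prime $p$, a set of $p^2$ points of $\AG(3,p)$ with at least $p$ undetermined directions is a cylinder.
\end{corollary}

\section{Size equals $p$}\label{sec:p}
We now consider the smaller factor of a tiling. To apply Corollary \ref{coro:weak}, we must show that it determines at least $p$ directions. Ball, G\'acs and Sziklai \cite{BGS08} applied the St\"ohr--Voloch bound to the curves defined by the power sums of a set of $p$ points, and we use the same curves. The reduction to two skew lines in the last step is an instance of a known phenomenon for Cayley--Bacharach sets \cite{LU22}, for which we give a direct argument.

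\begin{theorem}\label{th:directions}
A set $A$ of $p$ points of $\AG(3,p)$ which is not contained in a plane determines at least $p$ directions.
\end{theorem}
\begin{proof}
Since $A$ has at least four points, $p\ge5$. Suppose that $A$ determines fewer than $p$ directions, and list them as $\langle d_1\rangle,\dots,\langle d_{p-1}\rangle$, with repetitions if necessary. Put
\[
c(\xi)=\prod_{r=1}^{p-1}\xi\cdot d_r,\qquad S=\{\langle\xi\rangle\in\PG(2,p):c(\xi)\ne0\}.
\]
The set $S$ is nonempty, because $p-1$ lines do not cover $\PG(2,p)$. For $\langle\xi\rangle\in S$, the map $a\mapsto\xi\cdot a$ is a bijection from $A$ to $\F_p$.

\medskip
\textbf{Claim 1:} $e(S)\ge(p+5)/3$.

Let $f$ be a ternary form of degree $p-1$. The product $cf$ has degree $2(p-1)$, so its sum over $\F_p^3$ is zero by \eqref{eq:sum}. It also takes the same value at all nonzero $\F_p$-multiples of a vector. Hence $\sum_{\langle\xi\rangle\in S}c(\xi)f(\xi)=0$, and $S$ carries a relation of degree $p-1$.

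Consider a line $\xi\cdot w=0$ of $\PG(2,p)$ which meets $S$. The projection of $A$ along $w$ is injective, and its image is a non-collinear set of $p$ points of $\AG(2,p)$. The points of $S$ on this line give distinct directions which the image does not determine. By Theorem \ref{th:RM}, there are at most $(p-1)/2$ of them. The claim now follows from Proposition \ref{prop:plane}.

\medskip
\textbf{Claim 2:} As a subset of $\PG(3,\K)$, the set $A$ carries a relation of degree $k=\lceil(p+2)/3\rceil$.

Note that $3\le k\le p-2$ and $k<(p+5)/3$. For $0\le r\le k$, the form $\sum_{a\in A}(\xi\cdot a)^r$ takes the value $\sum_{t\in\F_p}t^r=0$ at every point of $S$. By Claim 1, it is the zero form. Comparing coefficients, we see that every polynomial of degree at most $k$ has sum zero over $A$. This proves the claim.

\medskip
\textbf{Claim 3:} If a plane $\pi$ of $\PG(3,\K)$ contains at least three points of $A$, then $A\setminus\pi$ is a collinear set of at least $k+1$ points.

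The set $A\setminus\pi$ is nonempty and carries a relation of degree $k-1$, so it has at least $k+1$ points. As $\K$ is infinite, we can choose a point $w\in\pi$ which lies on no line spanned by points of $A$, and on no plane other than $\pi$ spanned by points of $A$. The projection from $w$ is injective on $A$, and its image carries a relation of degree $k$. Since $p<3k$, Lemma \ref{lm:CB} shows that the image lies on a curve of degree $2$.

The image of $\pi$ is a line containing three points of this curve, so it is a component. The image of $A\setminus\pi$ must then lie on the other component. Hence $A\setminus\pi$ lies in a plane through $w$ different from $\pi$. By the choice of $w$, it does not span this plane, so it is collinear.

\medskip
Applying Claim 3 to a plane through any three points of $A$, we find a line $L$ containing $s\ge4$ points of $A$. We apply it again to a plane $\pi\supset L$ of $\PG(3,\K)$ with $A\cap\pi=A\cap L$. This shows that $p-s\ge4$ and that the other $p-s$ points of $A$ lie on a line $L'$. The lines $L$ and $L'$ are skew, because $A$ is not contained in a plane. Therefore no two of the $s(p-s)$ lines joining $A\cap L$ to $A\cap L'$ are parallel. So $A$ determines at least $s(p-s)\ge p$ directions, contrary to our assumption.
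\end{proof}

\begin{theorem}\label{th:redei}
Let $p$ be a prime and let $(A,B)$ be a normalized tiling of $\Z_p^3$ with $|A|=p$. If $A$ generates $\Z_p^3$, then $B$ is a subgroup. Consequently, $\Z_p^3$ has no full-rank tiling.
\end{theorem}
\begin{proof}
Since $A$ contains $0$ and generates the group, it is not contained in a plane. By Theorem \ref{th:directions} and Lemma \ref{lm:disjoint}, at least $p$ directions are not determined by $B$. By Corollary \ref{coro:weak}, $B$ is a union of $p$ lines with a common direction $\langle w\rangle$.

Let $\overline A$ and $\overline B$ be the images of $A$ and $B$ in $\F_p^3/\langle w\rangle$. By Lemma \ref{lm:disjoint}, $A$ does not determine $\langle w\rangle$. So both images have $p$ points, and $\overline A$ is not a line. If $\overline B$ determines a direction, then $B$ determines every direction which projects onto it. Hence no direction is determined by both $\overline A$ and $\overline B$. There are only $p+1$ directions in the plane, so Theorem \ref{th:RM} forces $\overline B$ to be a line. Thus $B$ is a plane through $0$, that is, a subgroup.

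In a full-rank tiling of $\Z_p^3$, neither factor can be $\{0\}$, so one of them has size $p$. The other would then be a proper subgroup, which proves the last assertion.
\end{proof}

Horak and Kim \cite{HK18} conjectured that if a tile of prime size contains $0$ and generates $\Z^n$, then every tiling of $\Z^n$ by its translates is a lattice tiling. They proved this for tiles of size at most $7$. Theorem \ref{th:redei} confirms it in dimension three for all sizes.

\begin{corollary}\label{coro:lattice}
Let $(V,T)$ be a normalized tiling of $\Z^3$, where $|V|=p$ is prime and $V$ generates $\Z^3$. Then $T$ is a lattice.
\end{corollary}
\begin{proof}
We first recall why $T$ is periodic; see \cite{S98,HK18}. Put $V^{(p)}=\{pv:v\in V\}$. In group ring notation, which makes sense because $V$ is finite, we have
\[
V^{(p)}T\equiv V^pT=V^{p-1}(VT)\equiv0\pmod p,
\]
since every coefficient of $VT$ is $1$ and $|V|=p$. For $t\in T$, the coefficient of $t$ in $V^{(p)}T$ is the number of $v\in V$ with $t-pv\in T$. It is positive because $0\in V$, so it equals $p$. Likewise, the coefficient of $t+pv$ equals $p$ for every $v\in V$, and hence $t+pv\in T$. As $V$ generates $\Z^3$, the set $T$ is a union of cosets of $p\Z^3$.

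Reduction modulo $p$ therefore gives a normalized tiling of $\Z_p^3$ in which the image of $V$ has size $p$ and generates the group. By Theorem \ref{th:redei}, the image of $T$ is a subgroup, and so $T$ is a lattice.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}
We have shown that, for every prime $p$, the cylinders are the only $p$-divisible sets of $p^2$ points in $\AG(3,p)$, and that $\Z_p^3$ has no full-rank tiling. The proofs need no computer and do not depend on the earlier results for small primes.

The primality of $p$ is used several times, for instance at the end of the proof of Lemma \ref{lm:point} and in passing from \eqref{eq:power} to a relation on lines. Some restriction of this kind is necessary, as the analogue of Theorem \ref{th:cylinder} fails over certain fields of non-prime order \cite{KM22}.

We have not treated higher dimensions. The generalized cylinder conjecture of \cite{KM22} over prime fields and the conjecture of Horak and Kim for $n\ge4$ are natural next questions. For the latter, a first difficulty is that a tile of size $p$ determines at most $\binom p2$ directions, however large the dimension is.

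\end{document}
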